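\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Area}{Area}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\CC{\mathbf C}
\def\RR{\mathbf R}
\def\CRed{C^*_{\rm red}}
\def\rel{{\rm rel}}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\X{\mathcal X}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \textbf{Step #1.}}

\begin{document}
\title{Kazhdan groups with prescribed non-tempered dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

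\begin{abstract}
We embed every countable group $H$ in a $2$-generated simple Kazhdan group $G$ whose non-tempered unitary dual can be listed completely. Every non-trivial irreducible representation of $G$ is either weakly equivalent to the regular representation, or induced from a unique non-tempered irreducible representation of $H$. This determines, in terms of $H$, the primitive ideal space of $G$ and all weak containments between its quasi-regular representations. As an application, we obtain simple Kazhdan groups whose non-trivial non-tempered irreducible representations form a finite set of any given size, a circle, or a Cantor set.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countable group, with unitary dual $\widehat G$ and primitive ideal space $\Prim(G)$. A unitary representation of $G$ is \textbf{tempered} if it is weakly contained in the regular representation $\la_G$. We write $J_G$ for the kernel of $C^*(G)\to\CRed(G)$. The spectrum of $J_G$ is the set $\widehat G_{\rm nt}$ of non-tempered classes in $\widehat G$, and it is empty exactly when $G$ is amenable.

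Induction from subgroups is a basic source of points in $\widehat G_{\rm nt}$. Bekka and Kalantar \cite{BK} asked when two quasi-regular representations $\la_{G/H}$ and $\la_{G/L}$ are weakly equivalent. They showed that if $H$ is non-amenable and malnormal, or more generally has a spectral gap property, then the finite dimensional irreducible representations of $H$ induce to irreducible representations of $G$ which are determined by their primitive ideals. Further results of this kind are in \cite{KS,GM,Mac}. For lattices in centre-free simple Lie groups of higher rank, Boutonnet and Houdayer \cite{BoH} proved that every weakly mixing representation weakly contains $\la_G$.

Each of these works describes a part of $\Prim(G)$. They leave open whether induction from a subgroup can account for the whole non-tempered dual, and what shapes this dual can take. Our main result shows that induction can account for all of it, with no restriction on the subgroup.

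\begin{thmx}\label{A}
Let $H$ be a countable group. There is an infinite simple $2$-generated group $G$ with property {\rm(T)} which contains $H$ as a malnormal subgroup and has the following properties.
\begin{itemize}
\item[(i)] The map $\sigma\mapsto\Ind_H^G\sigma$ is a homeomorphism from $\widehat H_{\rm nt}$ onto $\widehat G_{\rm nt}\setminus\{1_G\}$.
\item[(ii)] $\CRed(G)$ is simple, so every non-zero tempered representation of $G$ is weakly equivalent to $\la_G$.
\item[(iii)] $C^*(G)=\CC\oplus\A$, and there is an exact sequence
$$0\longrightarrow J_H\otimes\K\longrightarrow\A\longrightarrow\CRed(G)\longrightarrow0,$$
where $\K$ denotes the compact operators on $\ell^2(G/H)$.
\end{itemize}
\end{thmx}

Item (i) is a classification up to unitary equivalence, and it covers infinite dimensional $\sigma$. At the level of primitive ideals, $\Prim(G)$ consists of a copy of $\Prim(J_H)$ and exactly two further points. For these groups, the question of Bekka and Kalantar reduces to a question inside $H$.

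\begin{corx}\label{B}
Let $G$ be the group constructed in Theorem~\ref{A}.
\begin{itemize}
\item[(i)] Every proper subgroup of $G$ is amenable or conjugate into $H$.
\item[(ii)] If $L$ is amenable, then $\la_{G/L}\sim\la_G$. If $L,L'\le H$, then
$$\la_{G/L}\prec\la_{G/L'}\iff\la_{H/L}\prec\la_{H/L'}\oplus\la_H.$$
\end{itemize}
\end{corx}

Theorem~\ref{A} says that $J_G\cong\CC\oplus(J_H\otimes\K)$, and it can be iterated. For amenable $H$ it gives $J_G=\CC$, so that no $C^*$-algebra lies strictly between $C^*(G)$ and $\CRed(G)$. The question whether such an algebra exists for every non-amenable group is recorded in \cite{dLS}. A second application of the theorem produces ``complementary series'' of prescribed shape.

\begin{corx}\label{C}
For every countable amenable group $A$, there is a $2$-generated simple Kazhdan group $G$ such that $\CRed(G)$ is simple and $J_G\cong\CC\oplus(C^*(A)\otimes\K)$. In particular, $\widehat G_{\rm nt}\setminus\{1_G\}$ can be homeomorphic to any compact metrizable abelian group. There is also such a group with exactly one non-trivial non-tempered irreducible representation, and this representation is quasi-regular.
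\end{corx}

The group $G$ is a direct limit of groups which are hyperbolic relative to subgroups of $H$. This follows the pattern of the embedding theorems of Obraztsov \cite{Obr} and Osin \cite{Os10}, which control subgroups or conjugacy classes. Two further ingredients are needed to control representations.

The first is a criterion for weak containment in a representation induced from a peripheral subgroup (Theorem~\ref{dom}). It is a relative analogue of the criterion of Cowling, Haagerup and Howe \cite{CHH}, and it assumes nothing about the subgroup beyond finite generation.

The second is a way to force a norm estimate in all representations by adding relations (Theorem~\ref{kill}). If $c_1,\dots,c_N$ are group elements and $s_a=\pm1$, then expanding a square gives
$$\sum_{a\ne b}s_as_b\,c_a^{-1}c_b\ \ge\ -N$$
in the maximal $C^*$-algebra. We identify the products $c_a^{-1}c_b$, in a random way, with the terms of a high power of the element to be estimated. Sums of squares are familiar from the study of property (T) \cite{Zuk,Oz}, and random graphical presentations go back to Gromov \cite{Gr03}; see \cite{BLMM} for a recent use in group rings. Our relations must have density close to $1/2$, and we analyse them by adapting the method of Gromov and Ollivier \cite{Ol04}.

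Section~2 collects background material. Section~3 contains the weak containment criterion. In Section~4 we define the random relations and prove the norm estimate, and in Section~5 we show that the relations preserve relative hyperbolicity. The results stated above are proved in Section~6.

\section{Preliminaries}

\subsection{Representations}
All representations are unitary; $\prec$ and $\sim$ denote weak containment and weak equivalence. For $x\in\CC[G]$, we write $|x|$ for the pointwise absolute value of $x$. We write $\CC[G]_0$ and $\RR[G]_0$ for the elements whose coefficients sum to zero. For a representation $\sigma$ of a subgroup $H$, put
$$\|x\|_\sigma=\|(\Ind_H^G\sigma)(x)\|.$$
We have $\|\sigma(x|_H)\|\le\|x\|_\sigma$, and $\|\la_G(x)\|\le\|x\|_\sigma$ if $\la_H\prec\sigma$. If $x$ has non-negative coefficients, then $\|\la_{G/L}(x)\|$ increases with $L$, and equals $\|\la_G(x)\|$ when $L$ is amenable. If $H$ is malnormal, it acts freely on $G/H\setminus\{H\}$. The restriction of $\Ind_H^G\sigma$ to $H$ is then the sum of $\sigma$ and a multiple of $\la_H$.

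\subsection{Relatively hyperbolic groups}
Let $G$ and $H\le G$ be finitely generated, with $G$ hyperbolic relative to $H$. That is, $G$ has a finite presentation relative to $H$ with linear relative Dehn function \cite{Os06}. Let $X$ be a finite symmetric generating set of $G$, with word length $|\cdot|_X$ and metric $d_X$.

Words are written in the alphabet $X\sqcup(H\setminus\{1\})$. Paths, geodesics and the length $|\cdot|_\rel$ refer to the corresponding \textbf{relative Cayley graph}. The vertices of a word are the elements represented by its prefixes. We use the following facts.

\begin{itemize}
\item[(R1)] The relative Cayley graph is hyperbolic. There is an integer $\nu\ge1$ such that every vertex on a side of a geodesic triangle is within $d_X$-distance $\nu$ of a vertex on one of the other sides \cite[Theorem 3.26]{Os06}.
\item[(R2)] Call a side of a polygon isolated if it is an $H$-edge and no other $H$-edge of the polygon lies in the same left coset of $H$. There is $D\ge1$ such that, in a polygon with $k$ geodesic sides, the $X$-lengths of the isolated sides sum to at most $Dk$ \cite[Proposition 3.2]{Os07}.
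\item[(R3)] $H\cap gHg^{-1}$ is finite for $g\notin H$. An element of infinite order which is not conjugate into $H$ has virtually cyclic centralizer \cite{Os06}.
\item[(R4)] Suppose that $H\neq G$ and that $G$ is not virtually cyclic. Let $\alpha\in\RR[G]$ be symmetric, with non-negative coefficients and generating support, and let $\|\la_G(\alpha)\|<1\le\|\alpha\|_1$. Then $\omega=\sum_{k\ge0}\alpha^k$ satisfies, for some constant $C$,
$$\omega(gg')\le C\,\omega(g)\omega(g')\quad\text{whenever}\quad|gg'|_\rel=|g|_\rel+|g'|_\rel .$$
This is the relative Ancona inequality \cite{GGPY,DG}; for finite $H$, see \cite{Gou}.
\end{itemize}

\begin{lemma}\label{geo}
\begin{itemize}
\item[(i)] Given $g$ and $j$, the $j$-th vertex of a geodesic word for $g$ takes a uniformly bounded number of values. In particular, the number $N(g)$ of geodesic words for $g$ is finite.
\item[(ii)] If the endpoints of a geodesic are joined by a path of at most $m$ $X$-edges, then every vertex of the geodesic is within $d_X$-distance $\nu\lceil\log_2m\rceil$ of that path.
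\item[(iii)] The $X$-lengths of the letters of a geodesic word for $g$ sum to at most $3D|g|_X$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (i) is (R1) for bigons, and (ii) follows from (R1) by repeatedly halving the path. For (iii), close up the geodesic with $|g|_X$ $X$-edges, regard every edge as a side, and apply (R2).
\end{proof}

\subsection{Admissible pairs}
\begin{definition}
A pair $(G,H)$ as above is \textbf{admissible} if $H\ne G$, the group $G$ is not virtually cyclic, and some $K(G,1)$ is obtained from a $K(H,1)$ by attaching cells of dimension at most $2$.
\end{definition}

\begin{lemma}\label{adm}
Let $(G,H)$ be admissible.
\begin{itemize}
\item[(i)] $H$ is malnormal, and every finite subgroup of $G$ is conjugate into $H$.
\item[(ii)] The centralizer of a non-trivial element is virtually cyclic or conjugate into $H$.
\item[(iii)] If $H'\ge H$ is finitely generated and $F$ is free of finite rank, then $((G*_HH')*F,H')$ is admissible.
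\end{itemize}
\end{lemma}
\begin{proof}
The restriction map $H^j(G,M)\to H^j(H,M)$ is an isomorphism for all $j\ge3$ and all modules $M$. By a theorem of Serre (see \cite{Hue}), every non-trivial finite subgroup of $G$ therefore fixes exactly one point of $G/H$. Together with (R3), this gives (i) and (ii). In (iii), relative hyperbolicity follows from the combination theorem \cite{Dah}. The required classifying space is obtained by gluing a $K(H',1)$ along the $K(H,1)$ and adding circles.
\end{proof}

\section{Dominated representations}

In this section, $G$ and $H$ are finitely generated and $G$ is hyperbolic relative to $H$. We call a representation $\pi$ of $G$ \textbf{dominated} if
$$\|\pi(y)\|\le\|\la_{G/H}(|y|)\|\qquad\text{for all }y\in\CC[G].$$

\begin{theorem}\label{dom}
Let $\sigma$ be a representation of $H$ with $\la_H\prec\sigma$. If $\pi$ is dominated and $\pi|_H\prec\sigma$, then $\pi\prec\Ind_H^G\sigma$.
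\end{theorem}

We need three lemmas. The first is a variant of the usual proof of rapid decay (compare \cite{DS}).

\begin{lemma}\label{haag}
There is a constant $C$ with the following property. Let $m,L\ge1$. Let $y\in\RR[G]$ have non-negative coefficients and be supported on elements having a geodesic word with at most $m$ letters, all of $X$-length at most $L$. Then $\|\la_{G/H}(y)\|\le m^2C^L\|y\|_2$.
\end{lemma}
\begin{proof}
For $g\in\supp y$, fix such a word and let $V(g)$ be its set of vertices. For $p\in G/H$, fix a geodesic from $1$ to a point of $p$. Let $V(p)$ be the $(L+2\nu)$-neighbourhood, for $d_X$, of its first $m+2\nu+1$ vertices.

Suppose that $gp=p'$. The geodesic for $g$, the geodesic for $p'$, the $g$-translate of the geodesic for $p$, and at most one edge in $p'$ form a quadrilateral. By (R1), each point of $V(g)$ is $2\nu$-close to a vertex of the second or third side. Consecutive points of $V(g)$ are $L$-close, so there is $g_1\in V(g)\cap V(p')\cap gV(p)$. Put $g_2=g^{-1}g_1$ and $q=g_1^{-1}p'$. Then $g=g_1g_2^{-1}$, $p=g_2q$ and $p'=g_1q$. For non-negative $f,f'\in\ell^2(G/H)$, we get
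$$\langle\la_{G/H}(y)f,f'\rangle\le\sum_{g_1,g_2,q}Y(g_1,g_2)F(g_2,q)F'(g_1,q)\le\|Y\|_2\|F\|_2\|F'\|_2 .$$
Here $Y(g_1,g_2)=y(g_1g_2^{-1})$ if $g_1\in V(g_1g_2^{-1})$, and $F(g_2,q)=f(g_2q)$ if $g_2\in V(g_2q)$. Both vanish otherwise, and $F'$ is defined from $f'$ in the same way. Finally, $\|Y\|_2^2\le(m+1)\|y\|_2^2$ and $\|F\|_2^2\le\max_p|V(p)|\,\|f\|_2^2$, and likewise for $F'$.
\end{proof}

Consider a word $w=u_0h_1u_1\cdots h_ku_k$ with $h_i\in H$. Put $P_0=\{1\}$ and $P_i=H$ for $i>0$. Put $Q_k=\{1\}$ and $Q_i=H$ for $i<k$. Let $N_i(u)$ be the number of shortest paths from $P_i$ to $uQ_i$. We call $u_i$ \textbf{minimal} if it labels such a shortest path starting at $1$, and is non-empty in case $0<i<k$.

\begin{lemma}\label{long}
Suppose that $|h_i|_X>5D$ for all $i$. Then $w$ is geodesic if and only if every $u_i$ is minimal, and in that case $N(w)=\prod_iN_i(u_i)$.
\end{lemma}
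\begin{proof}
If some $u_i$ is not minimal, then $w$ can be shortened. For the converse we argue by induction, from right to left. Let $P$ be $\{1\}$ or $H$. Let $u$ label a shortest path from $P$ to $uH\ne P$, let $v$ label a shortest path from $H$ to $v$, and let $|h|_X>5D$.

Let $\gamma$ be a shortest path from $P$ to $uhv$. The paths $u,h,v,\gamma$ and at most one edge in $P$ form a polygon with at most five geodesic sides. By (R2), the side $h$ is not isolated. Hence $\gamma$ contains an $H$-edge in $uH$. So $uhv$ labels a shortest path from $P$ to its endpoint. Moreover, the shortest paths are exactly the concatenations of a shortest path from $P$ to $uH$, an $H$-edge, and a shortest path from $uH$ to $uhv$.
\end{proof}

\begin{lemma}\label{fact}
Let $x=x^*$ be supported in $X\cup\{1\}$, with $\|\la_G(x)\|\le1$, and fix $p$. For large $m$, there are polynomially many (in $m$) scalars $\gamma_\beta$ with $|\gamma_\beta|\le2^p$, and functions $f_{\beta,i}$ of the form $g\mapsto x^t(b^{-1}gb')$, such that
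$$x^m(v_0\cdots v_p)=\sum_\beta\gamma_\beta\prod_{i=0}^pf_{\beta,i}(v_i)$$
whenever the concatenation $v_0\cdots v_p$ is a geodesic word.
\end{lemma}
\begin{proof}
Let $T$ be the self-adjoint contraction of $\ell^2(G)$ with kernel $T(g,g')=x(g^{-1}g')$, and put $R=(1-zT)^{-1}$ for $|z|<1$. Let $B\subset G$ be finite, and let $P$ be the projection onto $\ell^2(B)$. Since $\operatorname{Re}R\ge1/2$, the operator $PRP$ on $\ell^2(B)$ has an inverse $\sum_sM_sz^s$ of norm at most $2$. Hence $\|M_s\|\le2$.

With $P^\perp=1-P$, the formula for the inverse of a block matrix gives
$$R-RP(PRP)^{-1}PR=P^\perp(1-zP^\perp TP^\perp)^{-1}P^\perp .$$
The entries of the right-hand side are sums over the paths which avoid $B$. Since $T$ is left invariant, we obtain the following. If every path of at most $m$ $X$-edges from $g$ to $g'$ meets $g_0B$, then for $t\le m$,
\begin{equation}\label{schur}
T^t(g,g')=\sum_{b,b'\in B}\ \sum_{t_1+s+t_2=t}T^{t_1}(g,g_0b)\,M_s(b,b')\,T^{t_2}(g_0b',g').
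\end{equation}

Put $g_i=v_0\cdots v_{i-1}$, and let $B_i$ be the $d_X$-ball of radius $2i\nu\lceil\log_2m\rceil$. By Lemma~\ref{geo}(ii), every path of at most $m$ $X$-edges from $g_iB_i$ to $g_{p+1}$ meets $g_{i+1}B_{i+1}$. Apply \eqref{schur} to $T^m(1,g_{p+1})$ with the set $g_1B_1$, then to the last factor with the set $g_2B_2$, and so on. Each $B_i$ has polynomial size, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dom}]
Let $x=x^*\in\CC[G]$ with $\|x\|_\sigma\le1$. We have to show that $\|\pi(x)\|\le1$. Enlarge $X$ so that $\supp x\subset X\cup\{1\}$. Fix $\eta>0$ and an integer $J\ge6D/\eta$. For large $m$, write
$$x^m=\sum_{w\text{ geodesic}}\frac{x^m(w)}{N(w)}\,w .$$

\step{1} We sort the words according to their long letters. Put $L_j=2^{-j}\eta m$ for $1\le j\le J$. Let $n_w(L)$ be the number of letters of $w$ of $X$-length greater than $L$. If $x^m(w)\ne0$, then $\sum_jL_jn_w(L_j)\le6Dm$, by Lemma~\ref{geo}(iii). So $L_jn_w(L_j)\le\eta m$ for some $j$. Take the largest such $j$, and put $k=n_w(L_j)\le2^J$. Write $w=u_0h_1u_1\cdots h_ku_k$, where the $h_i$ are the letters longer than $L_j$.

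The \emph{type} of $w$ consists of $j$, $k$ and the numbers $n_{u_i}(L_{j'})$ for $j'>j$. There are polynomially many types. Consider all geodesic words of a given type in which each $u_i$ has at most $m$ letters. By Lemma~\ref{long}, these are exactly the words for which $u_i\in U_i$ and $|h_i|_X>L_j$, where the $U_i$ are certain sets of minimal words.

\step{2} We estimate the contribution of one type. By Lemmas~\ref{long} and~\ref{fact}, it is a linear combination, with polynomially many bounded coefficients, of products $y_0z_1y_1\cdots z_ky_k$, where
$$y_i=\sum_{u\in U_i}\frac{f_i(u)}{N_i(u)}\,u,\qquad z_i=\sum_{h\in H,\ |h|_X>L_j}f_i'(h)\,h .$$
Here $f_i$ and $f_i'$ are two-sided translates of powers of $x$.

At most $N_i(u)$ words of $U_i$ represent the same element as $u$. So $\|y_i\|_2\le\|f_i\|_2\le1$. Since $\pi$ is dominated, Lemma~\ref{haag} gives $\|\pi(y_i)\|\le m^2C^{L_j}$.

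Next, $\|\pi(f_i'|_H)\|\le\|\sigma(f'_i|_H)\|\le\|f'_i\|_\sigma\le1$. The element $z_i$ differs from $f'_i|_H$ by at most $(|X|+1)^{L_j}$ terms, with coefficients bounded by $1$. So $\|\pi(z_i)\|\le C^{L_j}$, after increasing $C$.

The constant $C$ does not depend on $\eta$, and $(2k+1)L_j\le3\eta m$. Hence $\|\pi(x^m)\|$ is at most $C^{3\eta m}$ times a polynomial in $m$. This gives $\|\pi(x)\|\le C^{3\eta}$, and $\eta$ is arbitrary.
\end{proof}

We will use the theorem in the following finite form.

\begin{corollary}\label{finite}
Consider finitely many pairs $(x,\sigma)$, where $x\in\CC[G]_0$ and $\la_H\prec\sigma$, and let $\eta>0$. There is $y=y^*\in\RR[G]_0$ with $\|\la_{G/H}(|y|)\|<1$ such that, for each of the pairs and each representation $\pi$ of $G$,
$$\pi|_H\prec\sigma\ \text{ and }\ \|\pi(y)\|\le1\quad\Longrightarrow\quad\|\pi(x)\|\le\|x\|_\sigma+\eta .$$
\end{corollary}
\begin{proof}
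Let $\mathcal Y$ be the set of all $y\in\RR[G]_0$ with $\|\la_{G/H}(|y|)\|<1$. Fix one pair. We claim that the implication holds if the condition $\|\pi(y)\|\le1$ is imposed for all $y$ in a suitable finite subset of $\mathcal Y$.

Otherwise, an ultraproduct gives $\pi$ with $\pi|_H\prec\sigma$, with $\|\pi(x)\|\ge\|x\|_\sigma+\eta$, and with $\|\pi(y)\|\le1$ for all $y\in\mathcal Y$. Since $x\in\CC[G]_0$, we may remove the invariant vectors from $\pi$. Treating real and imaginary parts separately, we have
$$\|\pi(z(1-g))\|\le4\|\la_{G/H}(|z|)\|\qquad(z\in\CC[G],\ g\in G).$$
The ranges of the operators $1-\pi(g)$ span a dense subspace. For $\xi$ in this subspace, the inequality gives $\|\pi(z^*z)^N\xi\|\le C_\xi\|\la_{G/H}(|z|)\|^{2N}$ for all $N$. By the spectral theorem, $\pi$ is dominated. This contradicts Theorem~\ref{dom} and proves the claim.

Let $y_1,\dots,y_r\in\mathcal Y$ be the elements needed for all the pairs. Then $y=\sum_i(y_i^*y_i)^N$ has the required properties for large $N$.
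\end{proof}

\section{Sums of squares from random relations}

This section and the next one prove the following result.

\begin{theorem}\label{kill}
Let $(G,H)$ be admissible, let $E\subset G\setminus H$ be finite, and let $y=y^*\in\RR[G]_0$ satisfy $\|\la_{G/H}(|y|)\|<1$. There are an admissible pair $(\Gamma,H)$ and a homomorphism $G\to\Gamma$ which is the identity on $H$, maps no element of $E$ into $H$, and satisfies $\|y\|_{C^*(\Gamma)}\le1$.
\end{theorem}

\subsection{Weights}
Choose $\theta<1$ and a symmetric $\alpha\in\RR[G]$ with generating support such that $\alpha\ge|y|/\theta$ pointwise and $\|\la_{G/H}(\alpha)\|<1$. If $\|\alpha\|_1<1$, we can take $\Gamma=G$. So assume that $\|\alpha\|_1\ge1$, and take $X=\supp\alpha\setminus\{1\}$. Put
$$\omega=\sum_{k\ge0}\alpha^k\in\ell^2(G),\qquad d(g)=2\log_2\frac{\omega(1)}{\omega(g)} .$$
The function $\omega$ is of positive type. Splitting a path at its first visit to $g$ shows that $\omega(g)\omega(g')\le\omega(1)\omega(gg')$. So $d$ is non-negative, symmetric and subadditive. Moreover,
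\begin{equation}\label{major}
|y^k(g)|\le\theta^k\omega(1)\,2^{-d(g)/2}.
\end{equation}

We also need a supply of padding words. Let $F_2$ be free on $t_1,t_2$, put $G_1=G*F_2$, and add $t_1^{\pm1},t_2^{\pm1}$ to $X$. Let $\Omega\subset G_1$ consist of $G$, the positive words in $t_1,t_2$, and their inverses. On these words, let $d$ be the number of letters. We call $d(g)$ the \textbf{weight} of $g\in\Omega$. Every subword of a geodesic word for an element of $\Omega$ represents an element of $\Omega$.

\begin{lemma}\label{weights}
There are constants $C,C_0\ge1$ such that the following hold for $t\ge0$ and $r,K\ge1$.
\begin{itemize}
\item[(W1)] At most $C2^t$ elements of $\Omega$ have weight at most $t$.
\item[(W2)] If $vv'$ is a geodesic word for an element of $\Omega$, then $|d(vv')-d(v)-d(v')|\le C$.
\item[(W3)] If $g,g'\in\Omega$ and $g=u_1g'u_2$ with $|u_1|_X,|u_2|_X\le K$, then $|d(g)-d(g')|\le CK$.
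\item[(W4)] At most $2^{C_0r+t/2}$ elements $g\in\Omega$ satisfy $|g|_\rel\le r$ and $d(g)\le t$.
\item[(W5)] A coset of the centralizer of a non-trivial element of $G_1$ contains at most $C2^{t/2}$ elements of $\Omega$ of weight at most $t$.
\end{itemize}
\end{lemma}
\begin{proof}
For (W3), apply the retractions of $G_1$ onto $G$ and $F_2$ and use subadditivity. For the padding words, (W1), (W2) and (W4) are clear. So is (W5), because the centralizer meets $F_2$ in a cyclic group.

For elements of $G$, (W1) holds because $\omega\in\ell^2(G)$, and (W2) follows from (R4). Let $L\le G_1$ be amenable or conjugate into $H$. Then $\|\la_{G_1/L}(\alpha)\|\le\|\la_{G/H}(\alpha)\|<1$. The sum of $\omega$ over the points of $G$ in a coset of $L$ is a matrix coefficient of $(1-\la_{G_1/L}(\alpha))^{-1}$, so it is uniformly bounded. With Lemma~\ref{adm}, this gives (W5). It also gives $\sum_{h\in H}\omega(h)<\infty$. By (R4), the sum of $\omega$ over $\{g\in G:|g|_\rel\le r\}$ therefore grows at most exponentially in $r$. This gives (W4).
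\end{proof}

\subsection{The relations}\label{relations}
Fix an integer $q\ge1$ bounding $d$ on $X$, and $0<\ep<1/4$ with $\theta2^{\ep q}<1$. Let $k$ be a large even integer and put $n=qk$. In this subsection, $C$ denotes constants independent of $k$.

For $0\le\ell\le n$, let $W_\ell$ be the set of $g\in\supp y^k$ with $\lfloor d(g)\rfloor=\ell$. Let $z_\ell$ be the restriction of $-y^k$ to $W_\ell$. Let $\beta_\ell$ be the sum of the coefficients of $z_0+\dots+z_\ell$, so that $\beta_{-1}=\beta_n=0$. Let $D_\ell$ be the set of the $2^\ell$ positive words of length $\ell$ in $t_1,t_2$, and let $\tau_\ell$ be the uniform probability measure on $D_\ell$. Then
$$-y^k=\sum_{\ell=0}^ny_\ell,\qquad y_\ell=z_\ell+\beta_{\ell-1}\tau_\ell-\beta_\ell\tau_{\ell+1}\in\RR[G_1]_0 .$$
The element $y_\ell$ is supported in $A_\ell=W_\ell\cup D_\ell\cup D_{\ell+1}$. By (W1) and \eqref{major}, we have $|\beta_\ell|\le C\theta^k2^{\ell/2}$ and
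\begin{equation}\label{flat}
2^\ell\le|A_\ell|\le C2^\ell,\qquad\|y_\ell\|_\infty\le C\theta^k2^{-\ell/2}.
\end{equation}
Every element of $A_\ell$ has weight in $[\ell,\ell+1]$. We fix a geodesic word for it, which has at most $n+1$ letters.

A \textbf{sign vector} is a function $s\colon A_\ell\to\{0,\pm1\}$ with sum zero. With $p=\lceil\log_2|A_\ell|\rceil$, we can write
\begin{equation}\label{binary}
y_\ell=\|y_\ell\|_\infty\Big(\sum_{j=0}^p2^{-j}s_j+z\Big),\qquad\|z\|_1\le1,
\end{equation}
with sign vectors $s_j$. Indeed, round $2^py_\ell/\|y_\ell\|_\infty$ to an integer vector with sum zero and entries bounded by $2^p$. It has an even number of odd entries. Subtract a sign vector supported exactly on these entries, divide by $2$, and repeat.

For every $\ell\in[\ep n,n]$ and every sign vector $s$ in \eqref{binary}, we perform the following construction independently. The multisets
$$P^\pm=A_\ell\sqcup s^{-1}(\pm1)$$
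have the same size $N$. Put $M=\lceil2^{2\ep\ell}\rceil$ and $\Delta=\lfloor\sqrt{N/M}\rfloor$. Take $M$ disjoint complete graphs on $2\Delta$ vertices, and call them \textbf{cliques of level $\ell$}. In each clique, give the sign $+$ to half of the vertices and the sign $-$ to the others. Give each edge the product of the signs of its ends, and an arbitrary orientation.

There are $M\Delta(\Delta-1)$ positive and $M\Delta^2$ negative edges. Label them by uniformly random injections into $P^+$ and $P^-$, respectively. At most $4M\Delta$ members of each multiset remain unused. We write $w_{ab}$ or $w_e$ for the label of the oriented edge $e=ab$, and put $w_{ba}=w_{ab}^{-1}$.

Introduce a new generator $c_a$ for every vertex $a$ of every clique. Let $\Phi$ be the free product of $G_1$ and the free group on these generators, and define
$$\Gamma=\Phi/\langle\!\langle\,c_aw_{ab}c_b^{-1}\,\rangle\!\rangle .$$

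\begin{lemma}\label{sos}
For large $k$ and every labelling, $\|y\|_{C^*(\Gamma)}\le1$.
\end{lemma}
\begin{proof}
For a clique $Q$, put $f_Q=\sum_{a\in Q}\pm c_a$, using the signs of the vertices. We have $c_a^{-1}c_b=w_{ab}$ in $\Gamma$. Summing over the $M$ cliques attached to $s$, we get
$$\sum_Qf_Q^*f_Q=2M\Delta+s+s^*+z',\qquad\|z'\|_1\le16M\Delta .$$
So $s+s^*\ge-18M\Delta\ge-C2^{(1/2+\ep)\ell}$ in $C^*(\Gamma)$. By \eqref{flat} and \eqref{binary},
$$y_\ell+y_\ell^*\ge-C\theta^k2^{\ep n}$$
for $\ell\ge\ep n$. For $\ell<\ep n$, the same inequality follows from $\|y_\ell\|_1\le C\theta^k2^{\ell/2}$. Therefore $0\le y^k\le Cn(\theta2^{\ep q})^k$, and this is less than $1$ for large $k$.
\end{proof}

\section{The geometry of the quotient}

We now show that $(\Gamma,H)$ is admissible for a suitable labelling. Throughout, $K$ is an arbitrary fixed integer and $n\to\infty$. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on $K$. We write $\ell(\cdot)$ for the level of a vertex, an edge or a connected subgraph of a clique.

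\subsection{Coincidences between labels}
For a union $\Theta$ of edges of the cliques, put
$$\cost(\Theta)=\sum_Z\ell(Z)\Big(\frac{v(Z)}2-\ep\,(v(Z)-2)\Big).$$
Here $Z$ runs over the components of $\Theta$, and $v(Z)$ is the number of vertices of $Z$. There are $O(n2^{2\ep\ell})$ cliques of level $\ell$, each with $O(2^{(1/2-\ep)\ell})$ vertices. So a graph $\Theta$ with at most $K$ edges and prescribed levels occurs in the cliques at most $n^{O(1)}2^{\cost(\Theta)}$ times.

A subword $v$ of a label is \textbf{periodic} if it has more than $6\sqrt n$ letters and there is $u\in G_1\setminus\{1\}$ with the following property. Write $v=v_1v_2v_3$, where $v_1$ and $v_3$ have $\lfloor3\sqrt n\rfloor$ letters. Then $u$ moves some vertex of the initial segment $v_1$ to within $d_X$-distance $K$ of a vertex of that segment, and it does the same for the terminal segment $v_3$.

Periodic words of weight at most $t=O(n)$ represent at most $2^{t/2+O(\sqrt n)}$ elements. To see this, fix the integer parts of the weights of the $v_i$, and count $v_1$ and $v_3$ by (W4). By Lemma~\ref{geo}(i), these two elements determine $v_1^{-1}uv_1$ and $(v_1v_2)^{-1}u(v_1v_2)$, up to polynomially many choices. Thus $v_2$ lies in a specified coset of a centralizer, and (W5) and (W2) give the bound.

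Consider an ordered list of distinct edges. A \textbf{marking} of one of these edges is a subdivision of its label into at most $K\sqrt n$ subwords, each declared to be \emph{free}, \emph{loose}, \emph{periodic} or \emph{copied}. There are three requirements.
\begin{itemize}
\item At most $K$ subwords are declared periodic, and these are periodic.
\item A copied subword $v$ equals $u_1v'^{\pm1}u_2$ in $G_1$, with $|u_1|_X,|u_2|_X\le K$.
\item The source $v'$ is a subword of the label of an earlier edge, or of the part of the same label which precedes $v$.
\end{itemize}
The \textbf{saving} of the marking is
$$\kappa=\sum_{\text{copied}}d(v)+\frac12\sum_{\text{periodic}}d(v)+\sum_{\text{loose}}\Big(\frac{d(v)}2-C_0|v|_\rel\Big).$$

\begin{lemma}\label{count}
With probability tending to $1$, every list $\Theta$ of at most $K$ distinct marked edges satisfies $\sum_{e\in\Theta}\kappa_e\le\cost(\Theta)+n^{2/3}$.
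\end{lemma}
\begin{proof}
Fix the abstract oriented graph and its levels. Fix also the positions and kinds of all subwords, the positions of the sources, and the integer parts of all weights. There are $2^{O(\sqrt n\log n)}$ such patterns.

We count the labels fitting a given pattern, one edge after the other and from left to right. A free subword has $O(2^{d(v)})$ possible values, by (W1). Loose and periodic subwords were counted in (W4) and above. A copied subword has $O(1)$ possible values, by Lemma~\ref{geo}(i). By (W2), the number of tuples of labels is at most
$$2^{\sum_e(\ell(e)-\kappa_e)+O(\sqrt n\log n)}.$$
Given distinct edges carry given labels with probability $O(2^{-\sum_e\ell(e)})$. So the pattern occurs with probability at most $2^{\cost(\Theta)-\sum\kappa_e+O(\sqrt n\log n)}$. Now sum over the patterns which violate the inequality.
\end{proof}

By a diagonal argument, we fix one labelling for each $n$ in such a way that, for every $K$, the conclusion of Lemma~\ref{count} holds for all large $n$.

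\subsection{Diagrams and bands}
Let $\X$ be the Cayley graph of $\Phi$ in which the letters of $X\sqcup(H\setminus\{1\})$ have length $1$ and the letters $c_a$ have length $n$. It consists of copies of the relative Cayley graph of $G_1$ joined by separating edges. So it is hyperbolic, with a constant independent of $n$. Let $Y$ be a $K(\Phi,1)$ containing the graph $\X/\Phi$.

A \textbf{diagram} is a map to $Y$ from a compact connected planar surface $\Sigma$ whose boundary components read relators $(c_aw_{ab}c_b^{-1})^{\pm1}$, with the possible exception of one \emph{outer} component. The relator components are called \textbf{faces}. A face has an associated edge $ab$, one word side and two $c$-sides. A word is trivial in $\Gamma$ if and only if it is the outer boundary of a diagram.

Two faces \emph{cancel} if they have the same edge and opposite orientations, and corresponding points on them are joined by a simple arc whose image is a null-homotopic loop. Such a pair can be removed. A diagram without such a pair is \textbf{reduced}. We only consider diagrams with at most $K$ faces, whose outer boundary, if present, consists of at most $K$ sides. Each of these sides is a geodesic word in $G_1$ or a letter $c_a^{\pm1}$.

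A \emph{system of cuts} is a family of disjoint simple arcs which join the boundary components of $\Sigma$ in the pattern of a tree. The length of a cut is the distance in $\X$ between the endpoints of a lift. Choose a system whose total length is within $1$ of the infimum, and homotope the diagram so that the cuts map to geodesics. Cutting $\Sigma$ open gives a disc, whose boundary lifts to a geodesic polygon in $\X$ with $O(1)$ sides.

Triangulate this polygon by diagonals, and compare each triangle with a tripod. This pairs off the boundary points of the disc, by means of $O(1)$ orientation-reversing isometries between segments of sides. Paired points are at distance at most $\delta_0=O(1)$.

Suppose that a point of a cut, at distance more than $\delta_0+1$ from both ends of the cut, is paired with a point of $\partial\Sigma$. The chord between the two points, together with the appropriate part of the cut, could then replace the cut. The total length would drop by more than $1$, which is impossible. So all but $O(1)$ of the length of $\partial\Sigma$ is covered by pairs of segments of $\partial\Sigma$. We call these pairs \textbf{bands}.

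We trim the bands by $O(1)$ and discard those of length $O(1)$. Since the $c$-edges are long and separating, two kinds remain.
\begin{itemize}
\item A \emph{$c$-band} consists of two segments of equal length which run in opposite directions along the same $c$-edge of $\X$.
\item A \emph{word band} consists of two geodesic segments in the same copy of the relative Cayley graph of $G_1$.
\end{itemize}
Apply (R1) to the quadrilateral spanned by a word band. Away from the ends, each vertex of one segment is within $d_X$-distance $2\nu$ of a vertex of the other. After trimming again, we may thus assume that corresponding endpoints are vertices at $d_X$-distance at most $2\nu$. For the same reason, a word band can be cut into consecutive bands of this kind. By (W3), two such segments on faces have the same weight, up to $O(1)$.

In a reduced diagram, a $c$-band cannot join two faces with the same edge. Suppose that a word band joins faces with the same edge $e$, and that its segments lie on the translates $gw_e$ and $g'w_e$. Then $g\ne g'$. Otherwise both segments lie on one geodesic, the faces have opposite orientations, and they cancel.

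\subsection{An isoperimetric inequality}
For a set $\F$ of faces, let $\partial\F$ be the length of the part of these faces which is not covered by bands joining $\F$ to itself. Put $c=\ep^2/(13C_0)$. This constant does not depend on $K$.

\begin{lemma}\label{iso}
For large $n$, every non-empty set $\F$ of faces of a reduced diagram satisfies $\partial\F\ge cn|\F|^{2/3}$.
\end{lemma}
\begin{proof}
Write $\partial\F=\partial_w+\partial_c$, according to word sides and $c$-sides. Let $m_e$ be the number of faces in $\F$ with edge $e$. List the edges with $m_e>0$ in order of decreasing $m_e$, and put
$$p_e=m_e^{2/3},\qquad\psi_e=m_e^{-1/3}.$$
Thus $\psi_e\le1$, and $\psi_e$ is non-decreasing along the list.

\step{1} We define a marking on each face of $\F$, with $K$ replaced by a larger constant. Consider a word band joining $\F$ to itself.
\begin{itemize}
\item[(a)] If the two edges are different, declare the segment on the later edge copied and the other one free.
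\item[(b)] Suppose that the edges are equal and the band reverses the direction of the label. Discard $O(1)$ letters around the centre of this reflection. At most two bands remain, and in each of them one segment precedes the other in the label. Declare the later segment copied and the earlier one free.
\item[(c)] Suppose that the edges are equal and the band shifts the label by more than $\sqrt n$ letters. Cut it into $O(\sqrt n)$ bands, in each of which one segment precedes the other, and proceed as in (b).
\item[(d)] Suppose that the edges are equal and the shift is at most $\sqrt n$. Since the two translates of the label are distinct, each segment is periodic or has at most $6\sqrt n$ letters. Declare it periodic or loose accordingly.
\end{itemize}
Declare everything else loose. The total number of loose letters is at most $\partial_w+O(\sqrt n)$.

In (a)--(c), the copied segment belongs to the edge with the larger or equal value of $\psi$, and the two segments have the same weight up to $O(1)$. Let $\kappa_e$ be the largest saving of a face with edge $e$. Sum the savings of all faces with the coefficients $\psi_e$. Using (W2), we obtain
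\begin{equation}\label{lower}
\sum_ep_e\kappa_e\ge\frac12\sum_ep_e\ell(e)-C_0\partial_w-o(n).
\end{equation}

\step{2} For a vertex $a$, let $p_1(a)\ge p_2(a)$ be the two largest of the numbers $p_e$ with $e\ni a$, where $p_2(a)=0$ if there is only one edge. Put $R(a)=\sum_{e\ni a}p_e-p_1(a)$.

For each $t\ge0$, the edges with $p_e>t$ form an initial part $\Theta_t$ of the list, and Lemma~\ref{count} applies to it. In a component $Z$ of $\Theta_t$, the number of vertices of degree at least $2$ is at most $3(v(Z)-2)$. Integrating over $t$ gives
$$\sum_ep_e\kappa_e\le\sum_a\ell(a)\Big(\frac{p_1(a)}2-\frac\ep3p_2(a)\Big)+o(n).$$
Also $\sum_ep_e\ell(e)=\frac12\sum_a\ell(a)(p_1(a)+R(a))$. With \eqref{lower}, this yields
\begin{equation}\label{vertex}
\sum_a\ell(a)B(a)\le C_0\partial_w+o(n),\qquad B=\frac{R-p_1}4+\frac\ep3p_2 .
\end{equation}

\step{3} Let $n\,u(a)$ be the uncovered length on the sides of $\F$ labelled $c_a^{\pm1}$, so that $n\sum_au(a)=\partial_c$. Let $m_1\ge m_2\ge\cdots$ be the multiplicities of the edges at $a$. Since $c$-bands join different edges, $m_1\le\sum_{j\ge2}m_j+u(a)$. Multiplying by $m_1^{-1/3}$, we get
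$$p_1\le(p_2/p_1)^{1/2}R+u .$$
If $p_2\le p_1/4$, then $p_1\le R/2+u$, and so $B+u/3\ge(p_1+R)/12$. If $p_2>p_1/4$, we use $R-p_1+u\ge0$ to get
$$B+\frac u4\ge\frac{R-p_1+u}4+\frac\ep{12}p_1\ge\frac\ep{24}(p_1+R).$$
So in both cases $B+u/3\ge\frac\ep{24}(p_1+R)$. Insert this in \eqref{vertex} and use $\ep n\le\ell\le n$. We find
$$\frac{\ep^2}{12}\,n\sum_em_e^{2/3}\le C_0\partial_w+\frac{\partial_c}3+o(n).$$
Since $\sum_em_e^{2/3}\ge|\F|^{2/3}\ge1$, the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{kill}}
Let $\mathcal P$ be the following presentation of $\Gamma$. Its generators are the $c_a$ and all non-trivial $g\in G_1$ with $|g|_\rel\le n+1$. Its relators are the words $c_aw_{ab}c_b^{-1}$ and all relations of length at most $3$ which hold in $G_1$. Below, $|W|$ and $\Area(W)$ refer to $\mathcal P$.

We use the local-to-global principle of Gromov and Papasoglu \cite{Pap}, in a form which holds for arbitrary $2$-complexes \cite[Appendix A]{Ol04}.

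\smallskip
\noindent\textit{For every $C_1$ there is $K_1$ with the following property. Consider a presentation, not necessarily finite, whose relators have length at most $3$. If $\Area(W)\le C_1|W|^{7/4}$ for all null-homotopic words of area at most $K_1$, then $\Area(W)\le K_1|W|$ for all null-homotopic words.}

\step{1} \textit{There is $C_1$, independent of $K$, such that for large $n$ every null-homotopic word $W$ of area at most $K$ satisfies $\Area(W)\le C_1|W|^{7/4}$.}

First, a word of length $N$ which is trivial in $\Phi$ has area at most $C'N\log(N+1)$, with $C'$ an absolute constant. Indeed, it is enough to treat words in $G_1$. Triangulate the corresponding polygon dyadically by geodesics. By thinness, a geodesic triangle of perimeter $p$ is filled by at most a constant times $1+p/n$ relators.

Now let $\Area(W)\le K$. We may assume that $|W|\le K$. Take a diagram for $W$ with the least possible number $f$ of faces. It is reduced, and $f\le K$. Lemma~\ref{iso}, applied to all faces, gives $f\le(2|W|/c)^{3/2}$.

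Every cut has length $O(1)$. Indeed, deleting a cut splits the tree of boundary components into two parts, one of which consists of faces only. By Lemma~\ref{iso}, some band joins the two parts. A chord of this band has length $O(1)$ and could replace the cut.

Slide the endpoints of the cuts along $\partial\Sigma$ to endpoints of sides. Each cut then represents a word of length at most $10$ in $\mathcal P$. The boundary of the disc becomes a word of length $N\le|W|+23f$ which is trivial in $\Phi$. Hence $\Area(W)\le f+C'N\log(N+1)$, and the claim follows.

By the local-to-global principle, for all large $n$,
\begin{equation}\label{linear}
\Area(W)\le K_1|W|\quad\text{for every null-homotopic word }W,
\end{equation}
where $K_1$ does not depend on $n$.

\step{2} \textit{The pair $(\Gamma,H)$ is relatively hyperbolic.} Suppose that $g\in G_1\setminus\{1\}$ is trivial in $\Gamma$ and $|g|_\rel\le n+1$. By \eqref{linear}, it bounds a reduced diagram with between $1$ and $K_1$ faces. By Lemma~\ref{iso}, $|g|_\rel\ge cn/2$. So, for large $n$, the group $H$ embeds in $\Gamma$ and no element of $E$ is mapped into $H$.

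Add the generators $c_a$ and the finitely many new relators to a finite presentation of $G_1$ relative to $H$. For fixed $n$, the relators of $\mathcal P$ have bounded relative area in the resulting presentation. By \eqref{linear}, its relative Dehn function is linear. Moreover, killing $G_1$ maps $\Gamma$ onto a non-abelian free group. So $H\ne\Gamma$, and $\Gamma$ is not virtually cyclic.

\step{3} \textit{The complex $Y'$ obtained from $Y$ by attaching the new relators has $\pi_2(Y')=0$.} Up to homotopy, $Y'$ is a complex whose $2$-skeleton is the presentation complex of $\mathcal P$. Let $S$ be the universal cover of this $2$-skeleton. By \eqref{linear}, the $1$-skeleton of $S$ is hyperbolic with a constant depending only on $K_1$. So its Rips complex is contractible, for a parameter depending only on $K_1$ (see \cite{BrH}).

Map $S$ to the Rips complex by the identity on vertices. Map the $2$-skeleton of the Rips complex back to $S$, using geodesics and fillings of least area. It follows that $\pi_2(S)$ is generated by two kinds of spheres: images of boundaries of $3$-simplices, and spheres which compare a $2$-cell of $S$ with its image under the composite map. Each of them consists of at most $K_2$ cells, where $K_2$ depends only on $K_1$.

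Such a sphere gives a diagram without outer boundary and with at most $K_2$ faces. Removing cancelling pairs does not change its class in $\pi_2(Y')$. By Lemma~\ref{iso}, no face remains at the end. The sphere then lies in the aspherical space $Y$, so its class is trivial.

\step{4} \textit{The pair $(\Gamma,H)$ is admissible.} Since $(G,H)$ is admissible, $Y'$ is homotopy equivalent to a complex obtained from a $K(H,1)$ by attaching cells of dimension at most $2$. As $H$ embeds in $\Gamma$, the preimage of the $K(H,1)$ in the universal cover has contractible components. So the universal cover has no homology in degrees at least $3$. By Step 3, it is contractible.

Together with Lemma~\ref{sos}, this proves Theorem~\ref{kill}.\qed

\section{The limit group and its $C^*$-algebra}

\subsection{Construction}
Let $H$ be the union of finitely generated subgroups $H_0\le H_1\le\cdots$, with $H_0\ne\{1\}$ unless $H$ is trivial. Let $\upsilon$ be a representation of $H$ which is faithful on $C^*(H)$.

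Let $\Lambda$ be an infinite $2$-generated hyperbolic group with property (T) and a $2$-dimensional classifying space. Random groups of density between $1/3$ and $1/2$ are examples \cite{Ol05,Zuk,KK}. Let $\mu$ be the uniform probability measure on a finite symmetric generating set of $\Lambda$ containing $1$. There is $\rho<1$ such that $\|\pi(\mu)\|\le\rho$ for every representation $\pi$ of $\Lambda$ without non-zero invariant vectors.

We construct admissible pairs $(G_i,H_i)$, homomorphisms $G_{i-1}\to G_i$ extending the inclusions $H_{i-1}\le H_i$, and finite sets $E_i\subset G_i\setminus H_i$. We start with $G_0=H_0*\Lambda$ and $E_0=\{g_0\}$, where $g_0\in\Lambda\setminus\{1\}$.

At stage $i\ge1$, consider the group
$$G_i'=(G_{i-1}*_{H_{i-1}}H_i)*\langle t\rangle .$$
The pair $(G_i',H_i)$ is admissible, by Lemma~\ref{adm}. Choose finite sets $\mathcal T_i\subset\CC[G_{i-1}]_0$ and $F_i\subset G_{i-1}\setminus\{1\}$. By the usual bookkeeping, we can arrange two things for every $j$. Each element of $\CC[G_j]_0$ with Gaussian rational coefficients has its image in $\mathcal T_i$ for all large $i$. Each element of $G_j$ has its image in $F_i\cup\{1\}$ for all large $i$.

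We consider the following pairs $(x,\sigma)$, with $\sigma$ restricted to $H_i$:
\begin{itemize}
\item[(a)] $(x,\upsilon)$ and $(x,\la_H)$, for $x\in\mathcal T_i$;
\item[(b)] $\big(\frac1i\sum_{j=1}^it^jgt^{-j}-\mu^i,\ \la_H\big)$, for $g\in F_i$;
\item[(c)] if $i=1$ and $H\ne\{1\}$, the pair $((1-h_0)\mu^j,\upsilon)$, where $h_0\in H_0\setminus\{1\}$ and $2\rho^j<1/4$.
\end{itemize}
For each pair in (a), choose a unit vector $\xi$ of the induced representation which is supported on finitely many cosets $g_rH_i$ and satisfies $\|x\xi\|\ge\|x\|_\sigma-1/i$. Let $E$ consist of $E_{i-1}$ and of all the elements $g_r^{-1}gg_{r'}$ outside $H_i$, where $g\in\supp(x^*x)\cup\{1\}$.

Apply Corollary~\ref{finite} with $\eta=1/i$ to all these pairs, and then Theorem~\ref{kill}. This gives $G_i$, and we let $E_i$ be the image of $E$.

Let $G$ be the direct limit of the $G_i$. It contains $H$, and no element of any $E_i$ is mapped into $H$. By Lemma~\ref{adm}, $H$ is malnormal in $G$ and every finite subgroup of $G$ is conjugate into $H$. Consequently,
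\begin{equation}\label{orbit}
\text{a subgroup with a finite orbit in $G/H$ is conjugate into $H$.}
\end{equation}
Indeed, if the orbit is not a single point, then the subgroup acts faithfully on it by malnormality, and so is finite.

The vectors $\xi$ above define unit vectors for $\Ind_H^G\sigma$, with the same values of $\|x\xi\|$. So the pairs in (a) give, for $\sigma\in\{\upsilon,\la_H\}$ and every representation $\pi$ of $G$,
\begin{equation}\label{star}
\pi|_H\prec\sigma\quad\Longrightarrow\quad\|\pi(x)\|\le\|(\Ind_H^G\sigma)(x)\|\quad\text{for all }x\in\CC[G]_0 .
\end{equation}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{A} and Corollary~\ref{B}]
Let $\bar\Lambda$ be the image of $\Lambda$ in $G$.

\step{1} \textit{The group $\bar\Lambda$ has no finite orbit in $G/H$. In particular, $\bar\Lambda$ and $G/H$ are infinite.}

By \eqref{orbit}, it suffices to show that $\bar\Lambda$ is not conjugate into $H$. It contains the image of $g_0$, which lies outside $H$. This settles the case $H=\{1\}$. Otherwise, note that $\Lambda$ acts freely on $G_1'/H_1$. So the element $x$ in (c) has $\|x\|_\upsilon<1/4$, and hence $\|x\|_{C^*(G)}<5/4<\sqrt2$. Applying $x$ to $\delta_{\bar\Lambda}\in\ell^2(G/\bar\Lambda)$ shows that $h_0\in\bar\Lambda$. Thus $\bar\Lambda$ meets $H$ non-trivially without being contained in $H$. The claim follows from malnormality.

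\step{2} \textit{The algebra $\CRed(G)$ is simple.}

By Step 1, $\mu$ has norm at most $\rho$ in the regular representations of $G$ and of every $G_i'$. In the free product $G_i'$, Powers' estimate \cite{Pow} bounds the reduced norm of $\frac1i\sum_{j=1}^it^jgt^{-j}$ by $2/\sqrt i$. So the pairs in (b) give
$$\Big\|\frac1i\sum_{j=1}^i\la_G(t^jgt^{-j})\Big\|\le\frac2{\sqrt i}+2\rho^i+\frac1i\qquad(g\in F_i).$$
Hence averages of conjugates bring every element of $\CRed(G)$ arbitrarily close to its canonical trace. Since that trace is faithful, $\CRed(G)$ is simple. This proves Theorem~\ref{A}(ii).

\step{3} \textit{The structure of $C^*(G)$.}

Let $\A$ be the $C^*$-algebra generated by $\Ind_H^G\upsilon$, and let $I$ be the kernel of $1_G$ in $C^*(G)$. By \eqref{star}, the map $I\to\A$ is isometric. By Step 1, $\Ind_H^G\upsilon$ has no non-zero $\bar\Lambda$-invariant vector, so $\mu$ has norm at most $\rho$ in $\A$. Thus $1-\mu\in I$ is invertible in $\A$, and $I\to\A$ is onto. It follows that $C^*(G)=\CC\oplus\A$.

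Choose representatives $g_r$ of the cosets in $G/H$, and realize $\Ind_H^G\upsilon$ on the tensor product of the space of $\upsilon$ with $\ell^2(G/H)$. By malnormality, an element $z\in J_H$ acts by zero away from the coset $H$. So $g_rzg_{r'}^{-1}$ acts as $\upsilon(z)\otimes e_{rr'}$. These elements span a closed ideal $\mathcal J\cong J_H\otimes\K$ of $\A$.

A faithful representation of $\A/\mathcal J$ is tempered on $H$. By \eqref{star} with $\sigma=\la_H$, and since $I\to\A$ is onto, it is tempered. Conversely, $\la_G$ factors through $\A/\mathcal J$. So $\A/\mathcal J=\CRed(G)$, which proves Theorem~\ref{A}(iii).

The non-degenerate representations of $\mathcal J$ are the representations $\sigma\otimes\mathrm{id}$, with $\sigma$ a non-degenerate representation of $J_H$. The extension of $\sigma\otimes\mathrm{id}$ to $\A$ is $\Ind_H^G\sigma$. Passing to spectra gives Theorem~\ref{A}(i).

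\step{4} \textit{Subgroups.}

Let $L$ be a proper non-amenable subgroup of $G$. By Step 3, $\la_{G/L}$ is the direct sum of a multiple of $1_G$, a representation $\Ind_H^G\sigma$, and a tempered representation. The vector $\delta_L$ is $L$-invariant but not $G$-invariant. Its tempered component vanishes, because $L$ is not amenable. So $\Ind_H^G\sigma$ has a non-zero $L$-invariant vector, and $L$ has a finite orbit in $G/H$. With \eqref{orbit}, this proves Corollary~\ref{B}(i).

The infinite Kazhdan group $\bar\Lambda$ is not amenable and not conjugate into $H$. Hence $G=\bar\Lambda$, and $G$ is infinite, $2$-generated and has property (T). A proper normal subgroup of $G$ is amenable or contained in $H$. In the first case it is trivial by Step 2, and in the second by malnormality. So $G$ is simple.

\step{5} \textit{Quasi-regular representations.}

If $L$ is amenable, then $\la_{G/L}$ is tempered, and Step 2 gives $\la_{G/L}\sim\la_G$. Now let $L,L'\le H$. If $\la_{G/L}\prec\la_{G/L'}$, restriction to $H$ gives $\la_{H/L}\prec\la_{H/L'}\oplus\la_H$. Conversely, this relation implies $\la_{G/L}\prec\la_{G/L'}\oplus\la_G$ by induction, so it remains to see that $\la_G\prec\la_{G/L'}$.

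The algebra $\mathcal J$ is stable, so it has no non-zero unital quotient. Since $\A/\mathcal J$ is simple, every proper ideal of $\A$ therefore lies in $\mathcal J$. Thus every non-zero representation of $\A$, and in particular $\la_{G/L'}$, weakly contains $\la_G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $R$ be the group given by Theorem~\ref{A} for the trivial group, so that $J_R=\CC$. Put $H=R\times A$. Since $C^*(A)=\CRed(A)$ is nuclear, we have
$$C^*(H)=C^*(A)\oplus\big(\CRed(R)\otimes C^*(A)\big),\qquad J_H\cong C^*(A).$$
Apply Theorem~\ref{A} to $H$. For abelian $A$, the space $\widehat G_{\rm nt}\setminus\{1_G\}$ is homeomorphic to the dual group of $A$. For trivial $A$, its only point is $\la_{G/R}$.
\end{proof}

\begin{thebibliography}{GGPY}
\bibitem[BK]{BK} B. Bekka and M. Kalantar, \textit{Quasi-regular representations of discrete groups and associated $C^*$-algebras}, Trans. Amer. Math. Soc. 373 (2020), 2105--2133.
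\bibitem[BoH]{BoH} R. Boutonnet and C. Houdayer, \textit{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. IH\'ES 133 (2021).
\bibitem[BrH]{BrH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[BLMM]{BLMM} E. Bunina, W. Lee, A. Miasnikov and K. Muliarchyk, \textit{Hyperbolicity and zero divisors in random graphical groups}, arXiv:2611.30651.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \textit{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[Dah]{Dah} F. Dahmani, \textit{Combination of convergence groups}, Geom. Topol. 7 (2003).
\bibitem[DS]{DS} C. Dru\c tu and M. Sapir, \textit{Relatively hyperbolic groups with rapid decay property}, Int. Math. Res. Not. (2005).
\bibitem[DG]{DG} M. Dussaule and I. Gekhtman, \textit{Stability phenomena for Martin boundaries of relatively hyperbolic groups}, Probab. Theory Related Fields 179 (2021).
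\bibitem[GGPY]{GGPY} I. Gekhtman, V. Gerasimov, L. Potyagailo and W. Yang, \textit{Martin boundary covers Floyd boundary}, Invent. Math. 223 (2021).
\bibitem[GM]{GM} M. Gerasimova and N. Monod, \textit{A family of exotic group $C^*$-algebras}, arXiv:2305.01990.
\bibitem[Gou]{Gou} S. Gou\"ezel, \textit{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Gr]{Gr03} M. Gromov, \textit{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).
\bibitem[Hue]{Hue} J. Huebschmann, \textit{Cohomology theory of aspherical groups and of small cancellation groups}, J. Pure Appl. Algebra 14 (1979).
\bibitem[KS]{KS} M. Kalantar and E. Scarparo, \textit{Boundary maps, germs and quasi-regular representations}, Adv. Math. 394 (2022).
\bibitem[KK]{KK} M. Kotowski and M. Kotowski, \textit{Random groups and property (T): \.Zuk's theorem revisited}, J. Lond. Math. Soc. 88 (2013).
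\bibitem[dLS]{dLS} T. de Laat and T. Siebenand, \textit{Exotic group $C^*$-algebras of simple Lie groups with real rank one}, Ann. Inst. Fourier 71 (2021), 2117--2136.
\bibitem[Mac]{Mac} C. MacMahon, \textit{Existential inclusions of bi-exact groups are conjugacy representation rigid}, arXiv:2606.19322.
\bibitem[Obr]{Obr} V. N. Obraztsov, \textit{An embedding theorem for groups and its corollaries}, Mat. Sb. 180 (1989).
\bibitem[Ol1]{Ol04} Y. Ollivier, \textit{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).
\bibitem[Ol2]{Ol05} Y. Ollivier, \textit{A January 2005 invitation to random groups}, Ensaios Matem\'aticos 10 (2005).
\bibitem[Os1]{Os06} D. Osin, \textit{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem[Os2]{Os07} D. Osin, \textit{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
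\bibitem[Os3]{Os10} D. Osin, \textit{Small cancellations over relatively hyperbolic groups and embedding theorems}, Ann. of Math. 172 (2010).
\bibitem[Oz]{Oz} N. Ozawa, \textit{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[Pap]{Pap} P. Papasoglu, \textit{An algorithm detecting hyperbolic groups}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25 (1996), 193--200.
\bibitem[Pow]{Pow} R. Powers, \textit{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. 42 (1975).
\bibitem[\.Zuk]{Zuk} A. \.Zuk, \textit{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).
\end{thebibliography}
\end{document}
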